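\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathbb B}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}

\title{K\"ahler--Finsler rigidity of the Kobayashi metric\\
on complete hyperbolic manifolds}
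\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Kobayashi metric of a connected complex manifold is a
complete K\"ahler--Finsler metric if and only if the manifold is covered by
the unit ball. No symmetry, boundary, compactness, embedding in $\C^n$ or
curvature bound is assumed, and completeness cannot be omitted. The result
follows from a comparison at one point: on a taut manifold, a complete
K\"ahler--Finsler metric of holomorphic curvature at least $-4$ that is
dominated by the Kobayashi metric on a single tangent space is the Kobayashi
metric of a ball quotient.
\end{abstract}

\section{Introduction and main results}

Let $F$ be a smooth strongly pseudoconvex complex Finsler metric, let
$G=F^2$, and let $\Gamma^i_{j;k}$ be the horizontal coefficients of its
Chern--Finsler connection. Three versions of the K\"ahler condition are
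relevant here (see \cite{AP,GZ}):
\begin{itemize}
\item weakly K\"ahler--Finsler: $G_i(\Gamma^i_{j;k}-\Gamma^i_{k;j})v^j=0$;
\item K\"ahler--Finsler: $(\Gamma^i_{j;k}-\Gamma^i_{k;j})v^j=0$;
\item K\"ahler--Berwald: $\Gamma^i_{j;k}$ is symmetric in $j,k$ and does not
depend on $v$.
\end{itemize}
By Lempert's theory \cite{Le}, the Kobayashi metric $F_K$ of a smooth bounded
strongly convex domain always satisfies the first condition. The second one
holds on every manifold covered by the unit ball $\B^n$. This leads to the
following question.

\begin{question}\label{ques}
On which complete hyperbolic manifolds is $F_K$ a K\"ahler--Finsler metric?
\end{question}

H.~Gaussier and A.~Zimmer \cite{GaZ} showed that a bounded strongly
pseudoconvex domain with K\"ahler Kobayashi metric is covered by $\B^n$.
X.~Ge and X.~Zhou conjectured the same conclusion under the K\"ahler--Finsler
condition (see \cite[Conjecture 1.1]{Ge}). Ge \cite{Ge} settled the balanced
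case: a bounded balanced pseudoconvex domain on which $F_K$ is
K\"ahler--Finsler near the origin is a Hermitian ellipsoid. J.~Li, L.~Li and
C.~Qiu \cite{LLQ} then proved the conjecture for all bounded strongly
pseudoconvex domains with smooth boundary.

Ge and Zhou \cite{GZ} proved that K\"ahler--Finsler metrics are
K\"ahler--Berwald (see also \cite{GKF}), and that a K\"ahler--Berwald
Kobayashi metric is K\"ahler. They deduced rigidity for strongly pseudoconvex
domains with $C^2$ boundary. Using Stanton's theorem \cite{St}, they also
obtained it for complete hyperbolic manifolds on which the Kobayashi and
Carath\'eodory metrics agree at some point.

In each of these results, the extra hypothesis supplies extremal discs that
are well understood. We answer Question \ref{ques} without such a hypothesis.
Throughout, manifolds are connected, and the term K\"ahler--Finsler includes
smoothness and strong pseudoconvexity.

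\begin{theorem}[cf. Subsection \ref{sub-KF}]\label{main}
Let $M$ be a complex manifold of dimension $n$. Its Kobayashi metric is a
complete K\"ahler--Finsler metric if and only if the universal cover of $M$
is biholomorphic to $\B^n$.
\end{theorem}

\begin{remark}
Completeness is necessary. For $n\ge2$, the manifold $\B^n\setminus\{0\}$ is
simply connected and is not biholomorphic to $\B^n$. Yet its Kobayashi metric
is the restriction of that of $\B^n$. Indeed, if $f$ is a disc in $\B^n$ with
$f(0)\neq0$ and $r<1$, then $f(r\zeta)+\zeta^2c$ omits $0$ for almost every
small $c\in\C^n$.
\end{remark}

\begin{remark}
Bounded strongly pseudoconvex domains are complete hyperbolic, so Theorem
\ref{main} contains the conjecture of Ge and Zhou. On the special domains of
\cite{Ge,GZ,LLQ} it suffices to impose the K\"ahler--Finsler condition near
the origin or near the boundary. Here it is imposed on all of $M$, and we do
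not reprove those local refinements.
\end{remark}

By an observation of B.~Wong \cite{Wo}, a smooth Kobayashi metric has
holomorphic curvature at least $-4$. Theorem \ref{main} is therefore the case
$F=F_K$ of the next result. In it, $F_K$ need not be smooth, and it is
compared with $F$ at one point only.

\begin{theorem}[cf. Subsection \ref{sub-KF}]\label{onepoint}
Let $M$ be a taut complex manifold of dimension $n$, and let $F$ be a
complete K\"ahler--Finsler metric on $M$ with holomorphic curvature at least
$-4$. Suppose that for some $o\in M$,
\[
F(o;v)\le F_K(o;v)\qquad\text{for all }v\in T^{1,0}_oM .
\]
Then the universal cover of $M$ is biholomorphic to $\B^n$, and $F=F_K$
everywhere.
\end{theorem}

The main work is the case where $F$ is K\"ahler. We build on the variational
method of OpenAI's proof of canonical ampleness for compact hyperbolic
K\"ahler manifolds \cite{OAI}; see \cite{Iw,QT,Zh} for further work on
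compact manifolds. From \cite{OAI} come the use of discs that are extremal
for a functional with an area penalty, their regularity by dilation, and the
trace of the second variation in a frame that is unitary on the circle.

Two further problems have to be solved. First, rigidity needs the exact
constant of the ball. We obtain it by putting the K\"ahler--Einstein
potential of the unit ball of $T_o^{1,0}M$ into the functional. Second, $M$
may be noncompact with unbounded curvature, so extremal discs may escape to
infinity. We confine them by conformal weights, and we absorb the resulting
curvature terms by shrinking the source disc non-uniformly. The weights exist
because a lower bound on holomorphic curvature forces at most exponential
volume growth. The passage from K\"ahler to K\"ahler--Finsler metrics uses
holonomy, as in \cite{GZ}.

Section \ref{sec-Finsler} fixes notation and recalls known facts. Section
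\ref{sec-weights} proves the volume estimate and constructs the weights.
Section \ref{sec-rigid} proves the rigidity theorems.

\section{Complex Finsler geometry}\label{sec-Finsler}

\begin{definition}[\cite{AP}]
A smooth strongly pseudoconvex complex Finsler metric on $M$ is a function
$F:T^{1,0}M\to[0,\infty)$ with $F(z;\lambda v)=|\lambda|F(z;v)$ for
$\lambda\in\C$, such that off the zero section $G=F^2$ is smooth and the
fiber Levi matrix $(G_{i\bar j})$ is positive definite. It is complete if its
length distance is complete.
\end{definition}

Subscripts on $G$ denote fiber derivatives before a semicolon and base
derivatives after it. Thus
$\Gamma^i_{j;k}=\partial(G^{\bar si}G_{\bar s;k})/\partial v^j$. The
holomorphic curvature $H_F(v)$ is the supremum of the Gaussian curvatures of
$f^*F$ at $0$, taken over holomorphic discs $f$ with $f'(0)\in\C^*v$
\cite[Section 2.5]{AP}. The metric $|d\zeta|/(1-|\zeta|^2)$ on the unit disc
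$\D$ has curvature $-4$.

We use the following structure theorem. Its first assertion is due to Ge and
Zhou \cite[Theorem 3.3]{GZ}, and is also proved in \cite[Theorem 1.1]{GKF}.
The second is due to Aikou \cite{Ai}.

\begin{theorem}[\cite{Ai,GZ}]\label{berwald}
Every K\"ahler--Finsler metric $F$ is K\"ahler--Berwald. Its coefficients
$\Gamma^i_{j;k}(z)$ are the Christoffel symbols of a K\"ahler metric $h_0$ on
$M$.
\end{theorem}

Since $G$ is constant along horizontal curves, $F$ is then invariant under
the parallel transport of $h_0$. Moreover
\begin{equation}\label{HF}
H_F(v)=-2G^{-2}G_i\,\frac{\partial\Gamma^i_{j;k}}{\partial\bar z^l}\,
v^jv^k\bar v^l .
\end{equation}
Let $N$ be a totally geodesic complex submanifold of $(M,h_0)$. The
connection and its curvature tensor restrict to $N$. Hence $F|_N$ is
K\"ahler--Berwald, and by \eqref{HF} its holomorphic curvature is the
restriction of $H_F$.

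The Kobayashi metric is
\[
F_K(z;v)=\inf\{a>0:\ f(0)=z,\ af'(0)=v
\text{ for some }f\in\mathcal O(\D,M)\}.
\]
Holomorphic maps do not increase it, and covering maps preserve it. The
manifold $M$ is taut if every sequence in $\mathcal O(\D,M)$ has a
subsequence that converges locally uniformly or diverges compactly. Complete
hyperbolic manifolds are taut, and so are covers and closed submanifolds of
taut manifolds. The Kobayashi distance is the length distance of $F_K$. See
\cite{Ko} for these facts.

\begin{lemma}[\cite{Wo}]\label{wong}
If $M$ is taut and $F_K$ is smooth and strongly pseudoconvex, then
$H_{F_K}\ge-4$.
\end{lemma}

\begin{proof}
Let $F_K(z;v)=1$. By tautness there is a disc $f$ with $f(0)=z$ and
$f'(0)=v$. The function $\log F_K(f;f')+\log(1-|\zeta|^2)$ is nonpositive and
vanishes at $0$. Hence $\partial_\zeta\partial_{\bar\zeta}\log F_K(f;f')\le1$
at $0$, which says that $f^*F_K$ has curvature at least $-4$ there.
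\end{proof}

For a K\"ahler metric $h$ we write $|v|^2=h_{i\bar j}v^i\bar v^j$ and
\[
\omega=\ii h_{i\bar j}dz^i\wedge d\bar z^j,\quad
\Ric=-\ddb\log\det h,\quad S=h^{\bar ji}\Ric_{i\bar j},\quad
\Box=h^{\bar ji}\partial_i\partial_{\bar j}.
\]
The real vector $v+\bar v$ has length $|v|$. The holomorphic curvature $H$ of
$|\cdot|$ is then the sectional curvature of complex lines. By Berger's
formula, the mean of $H$ over the unit sphere at a point is $4S/(n(n+1))$.
Therefore
\begin{equation}\label{berger}
H\ge-4\ \Longrightarrow\ S\ge-n(n+1),
\text{ with equality only at points where }H\equiv-4.
\end{equation}

\section{Volume growth and conformal weights}\label{sec-weights}

In this section $(M,h)$ is a complete K\"ahler manifold, $o\in M$,
$r=d(o,\cdot)$ and $B_R=\{r<R\}$.

\subsection{Volume growth}

Sharp volume bounds under a lower bound on $H$ are proved for compact
manifolds in \cite{DS}, and for balls in compact manifolds by a
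Monge--Amp\`ere method in \cite{VC}. We need only a rough bound, but on an
arbitrary complete manifold, and we give a full proof. Its radial comparison
argument is that of G.~Liu's three-circle theorem \cite{Liu}. We use the
following special case of a theorem of B.~Guan and Q.~Li.

\begin{theorem}[{\cite[Theorem 1.1]{GL}}]\label{guanli}
Let $(\overline W,\gamma)$ be a compact Hermitian manifold of dimension
$n\ge2$ with nonempty smooth boundary, and let $p>0$ be smooth on
$\overline W$. Suppose that $\underline\varphi\in C^\infty(\overline W)$
vanishes on $\partial W$ and satisfies $\gamma+\ddb\underline\varphi>0$ and
$(\gamma+\ddb\underline\varphi)^n\ge pe^{\underline\varphi}\gamma^n$. Then
there is $\varphi\in C^\infty(\overline W)$, vanishing on $\partial W$, with
$\gamma+\ddb\varphi>0$ and $(\gamma+\ddb\varphi)^n=pe^\varphi\gamma^n$.
\end{theorem}

\begin{proposition}\label{volume}
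If $H\ge-4$, then $\vol(B_R)\le Ce^{CR}$ for some $C$ and all $R\ge1$.
\end{proposition}

\begin{proof}
We may assume that $M$ is noncompact and, by Bishop's theorem, that $n\ge2$.
Fix $b,\tilde b\in C_c^\infty(B_2)$ with values in $[0,1]$, such that $b=1$
on $\overline B_1$ and $\tilde b=1$ on $\supp b$. Choose $C_0>0$ with
$-\ddb b\le C_0\omega$. Given $R\geq 1$, put
\[
D=e^{4R},\quad \Lambda=(1+C_0D)^n,\quad L=D+\log(1+\Lambda),\quad
q=e^{Db}\bigl(\tfrac12+\Lambda\tilde b\bigr)\le e^L .
\]

\textbf{Step 1.} A Monge--Amp\`ere equation.
Let $\delta=(36n^2L)^{-1}$. By completeness there is
$\chi_0\in C_c^\infty(M)$ with $0\le\chi_0\le1$, $\chi_0=1$ on $B_{R+1}$ and
$4|\partial\chi_0|^2\le\delta$. Take $\sigma\in C_c^\infty(M)$ with
$0\le\sigma\le1$ and $\sigma=1$ near $\supp\chi_0$, and a smooth domain
$W\Subset M$ containing $\supp\sigma$. For small $\epsilon>0$ put
$\chi=\epsilon+(1-\epsilon)\chi_0^2$, so that $|\partial\chi|^2\le\delta\chi$.
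We claim that the problem
\begin{equation}\label{MA}
\alpha:=\omega+\chi\ddb\varphi>0,\qquad \alpha^n=qe^\varphi\omega^n,\qquad
\varphi|_{\partial W}=0
\end{equation}
has a smooth solution on $\overline W$.

By Theorem \ref{guanli} with $\gamma=\omega/\chi$, it suffices to check that
$-L\sigma$ is a subsolution. Near $\supp\chi_0$ this follows from
$q\le e^L$. Off $\supp\chi_0$ we have $q=\frac12$, and the form
$\omega-\epsilon L\ddb\sigma$ is positive with $n$-th power at least
$\frac12\omega^n$ if $\epsilon$ is small. This proves the claim.

At an interior minimum of $\varphi$ we have $\alpha\ge\omega$. At an interior
maximum of $\varphi+Db$ we have $\alpha\le(1+C_0D)\omega$ if the point lies
in $\supp b$, and $\alpha\le\omega$ otherwise. So \eqref{MA} gives
\begin{equation}\label{C0}
-L\le\varphi\le\log2-Db .
\end{equation}
Considering $\supp b$ and its complement separately, we deduce
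\begin{equation}\label{mass}
\alpha^n\le\bigl(\tfrac12+3\Lambda\tilde b\bigr)\omega^n
\qquad\text{on }\{\varphi<0\}.
\end{equation}

\textbf{Step 2.} We show that $\varphi\le-1$ on $B_R$.
Let $\Phi(r)=2-e^{4(R+1-r)}$. By \eqref{C0}, $\varphi\le\Phi(r)$ where $r=1$
or $r=R+1$. Suppose that $\varphi-\Phi(r)$ has a local maximum at a point $x$
with $1<r(x)<R+1$. Let $c$ be a unit speed minimizing geodesic from $o$ to
$x$, with velocity $T$ at $x$. For small $\eta>0$ the function
$\tilde r=\eta+d(c(\eta),\cdot)$ is smooth near $x$, and $\tilde r\ge r$ with
equality at $x$. Thus $\varphi-\Phi(\tilde r)$ also has a local maximum at
$x$.

We have $\nabla^2\tilde r(T,T)=0$. The field $Jc'$ is parallel, and the plane
spanned by $c',Jc'$ has curvature at least $-4$. The index inequality for
$\sinh(2(s-\eta))Jc'(s)$ therefore gives
$\nabla^2\tilde r(JT,JT)\le2\coth(2(r(x)-\eta))<3$. So the Levi form of
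$\Phi(\tilde r)$ on the unit vector $\frac12(T-\ii JT)$ is at most
\[
\tfrac14(\Phi''+3\Phi')=-e^{4(R+1-r(x))}<-1 .
\]
This contradicts $\omega+\ddb\varphi>0$ on $B_{R+1}$. Hence
$\varphi\le\Phi(r)\le2-e^4$ for $1\le r\le R$. On $B_1$ the assertion follows
from \eqref{C0}.

\textbf{Step 3.} Comparison of masses.
Let $u=\max(-\varphi,0)$. It is Lipschitz, vanishes on $\partial W$, and
satisfies $0\le u\le L$. Put $m_k=\int_Wu\,\alpha^k\wedge\omega^{n-k}$ for
$0\le k\le n$. For $0\le j<n$ put $T_j=\alpha^j\wedge\omega^{n-1-j}$ and
\[
e_j=\int_W\chi\,\ii\partial u\wedge\bar\partial u\wedge T_j\ge0,\qquad
c_j=\int_Wu\,\ii\partial\chi\wedge\bar\partial u\wedge T_j .
\]
From $\partial\alpha=\chi^{-1}\partial\chi\wedge(\alpha-\omega)$ we get
$\partial T_j=j\chi^{-1}\partial\chi\wedge(T_j-T_{j-1})$, where terms with
index $-1$ are omitted. Stokes' theorem for
$u\chi\ii\bar\partial\varphi\wedge T_j$ gives
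$m_{j+1}-m_j=e_j+(j+1)c_j-jc_{j-1}$. Summing,
\begin{equation}\label{mk}
m_k=m_0+\sum_{j<k}e_j+kc_{k-1}.
\end{equation}
Set $N=m_0+\sum_{j<n}e_j$ and $m=\max_km_k$. The Cauchy--Schwarz inequality
gives $|c_j|^2\le L\delta\,e_jm_j$, so $n|c_j|\le\frac16\sqrt{Nm}$. By
\eqref{mk}, $m\le N+\frac16\sqrt{Nm}$, and hence $m\le4N$. Now \eqref{mk}
with $k=n$ and \eqref{mass} give
\[
\tfrac23m_0\le\tfrac23N\le m_n\le\tfrac12m_0+3\Lambda L\int_{B_2}\omega^n .
\]
By Step 2,
$\int_{B_R}\omega^n\le m_0\le18\Lambda L\int_{B_2}\omega^n\le Ce^{4(n+1)R}$.
\end{proof}

\subsection{Conformal weights}

The next construction starts from solutions that blow up at the boundary, in
the manner of Loewner and Nirenberg \cite{LN}. Liouville theorems under
volume growth, like the one in its second step, are standard; see \cite{PRS}.

\begin{lemma}\label{weights}
Suppose that $\vol(B_R)\le Ce^{CR}$, and that $S\ge-n(n+1)$ with strict
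inequality somewhere. Then there are constants $c_0,C_1>0$, a compact set
$E\ni o$, and a smooth function $\beta\ge0$ equal to a positive constant on
$M\setminus E$, with the following property. For all small $\tau>0$ there is
a smooth function $w_\tau\ge-1$ on $M$ with $w_\tau(o)=-c_0$ such that, for
$\lambda_\tau=e^{-w_\tau}$,
\begin{itemize}
\item[\rm(W1)] $\lambda_\tau(S/n-\Box w_\tau)\ge-(n+1)-C_1\tau$;
\item[\rm(W2)] $\ddb\lambda_\tau\le C_1\omega$;
\item[\rm(W3)] $|\partial w_\tau|^2\le C_1(\tau^{-1}+\tau^{-2}\beta^2)$;
\item[\rm(W4)] $w_\tau-w_{2\tau}\ge\beta^2/(2\tau)$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $V\in C_c^\infty(M)$ with $V\not\equiv0$ and
$0\le V\le\min(1,S/n+n+1)$. Consider
\begin{equation}\label{KO}
\Box w=(n+1)(e^w-1)+V .
\end{equation}
The constant $-1$ is a subsolution, and nonnegative constants are
supersolutions. Every solution satisfies $\Box w\ge(n+1)w$. Since
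$V\not\equiv0$, the strong maximum principle shows that a solution $w\le0$ on
$M$ is negative everywhere. If $M$ is compact, take a solution with
$-1\le w\le0$ and put $w_\tau=w$, $E=M$, $\beta=0$. Assume now that $M$ is
noncompact.

\textbf{Step 1.} Solutions on subdomains.
Let $U\Subset M$ be a smooth domain. Let $\varrho\in C^\infty(\overline U)$
be positive in $U$ and equal to $d(\cdot,\partial U)$ near $\partial U$. For
small $t>0$, let $w^t\ge-1$ solve \eqref{KO} in $U$ with boundary value
$-2\log t$. These solutions increase as $t\downarrow0$. We have
\[
\Box\bigl(-2\log(\varrho+t)\bigr)
=2(\varrho+t)^{-2}\bigl(|\partial\varrho|^2-(\varrho+t)\Box\varrho\bigr).
\]
Take $C$ large and independent of $t$. Then $-2\log(\varrho+t)+C$ is a
supersolution on $U$. Also $-2\log(\varrho+t)-C$ is a subsolution on a fixed
collar of $\partial U$, and is at most $-1$ on the rest of $U$. By
comparison, $w^t$ converges to a solution $w_U\ge-1$ with
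$|w_U+2\log\varrho|\le C$. Interior estimates on balls of radius comparable
to $\varrho$ give $|\nabla^kw_U|\le C\varrho^{-k}$ for $k=1,2$. Thus
$\lambda=e^{-w_U}$ tends to $0$ at $\partial U$, and
\begin{equation}\label{lam}
|\nabla\lambda|^2\le C\lambda,\qquad|\nabla^2\lambda|\le C\qquad\text{on }U .
\end{equation}

\textbf{Step 2.} The choice of $U$.
Along an exhaustion of $M$, the functions $w_U$ decrease to a solution
$w_\infty$ of \eqref{KO} on $M$. Let $y=\max(w_\infty,0)$. Then
$\Box w_\infty\ge y^2$ on $\{y>0\}$. Let $\xi$ be a Lipschitz cutoff equal to
$1$ on $B_R$ and to $0$ off $B_{2R}$, with $|\partial\xi|\le1/R$. For
$p\ge2$, multiplication by $\xi^{2p+4}y^p$ and integration by parts give
\[
\int(\xi^2y)^{p+2}\le\frac{(p+2)^2}{p}\int|\partial\xi|^2(\xi^2y)^{p+1}
\le\frac{4p}{R^2}\int(\xi^2y)^{p+1}.
\]
By H\"older's inequality,
$\|y\|_{L^{p+2}(B_R)}\le4pR^{-2}\vol(B_{2R})^{1/(p+2)}$. Taking
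$p=R\to\infty$ gives $y=0$. Hence $w_\infty<0$. We can therefore fix $U\ni o$
such that $w=w_U$ satisfies $w(o)=-c_0<0$. Extend $\lambda=e^{-w}$ by zero
outside $U$.

\textbf{Step 3.} Truncation.
Choose a smooth $\beta\ge0$ that vanishes near $\overline U$ and is a
positive constant outside a compact set $E$. Scale it so that
$|\Box(\beta^2)|\le1$. Let $\vartheta$ be a smooth probability density
supported in $[1,2]$, and put
\[
\Theta(x)=\int\max(x,s)\vartheta(s)\,ds,\qquad
\lambda_\tau=\tau\,\Theta(\lambda/\tau)\,e^{-\beta^2/\tau},\qquad
w_\tau=-\log\lambda_\tau .
\]
The function $\Theta$ is smooth, constant for $x\le1$, and equal to $x$ for
$x\ge2$. It satisfies $0\le\Theta'\le1$ and $\Theta(x)\ge\max(x,1)$. So
$w_\tau$ is smooth, and for small $\tau$ we have $w_\tau\ge-1$ and
$w_\tau(o)=-c_0$. Since $\tau\Theta(\lambda/\tau)$ is nondecreasing in
$\tau$, (W4) holds.

On $U$, (W2) and (W3) follow from \eqref{lam}, because
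$\lambda_\tau\ge\max(\lambda,\tau)$ and $\Theta''(\lambda/\tau)=0$ for
$\lambda\ge2\tau$. Off $U$, they follow by differentiating
$\tau\Theta(0)e^{-\beta^2/\tau}$ and using that $xe^{-x}$ is bounded for
$x\ge0$.

It remains to prove (W1). Where $\lambda>2\tau$ we have $w_\tau=w$, and
\[
\lambda(S/n-\Box w)=\lambda(S/n+n+1-V)-(n+1)\ge-(n+1).
\]
Elsewhere $\lambda_\tau\le2\tau$, so $\lambda_\tau S/n\ge-2(n+1)\tau$, and it
suffices to show $\lambda_\tau\Box w_\tau\le n+1$. Off $U$ we have
$\lambda_\tau\Box w_\tau\le2|\Box(\beta^2)|\le2$. On $U$ we have
$w_\tau=\theta(w)$, where
$\theta(x)=-\log\int\max(e^{-x},\tau s)\vartheta(s)\,ds$. This function is
concave, since an integral of log-convex functions is log-convex. Also
$0\le\theta'(w)\le\lambda/\lambda_\tau$ and $\Box w\le(n+1)/\lambda$. Hence
$\lambda_\tau\Box w_\tau\le\lambda_\tau\theta'(w)\Box w\le n+1$.
\end{proof}

\section{Rigidity of the Kobayashi metric}\label{sec-rigid}

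We first collect some facts on holomorphic discs. We then treat K\"ahler
metrics, and finally K\"ahler--Finsler metrics.

\subsection{Holomorphic discs}

Let $(M,h)$ be a complete K\"ahler manifold. Let $dm$ be Lebesgue measure on
$\D$ divided by $\pi$. Write $\av u_r$ for the mean of $u$ on
$\{|\zeta|=r\}$, and $\av u=\av u_1$. Suppose that
$u\in C^\infty(\D)\cap C(\overline\D)$ and $u_{\zeta\bar\zeta}\in L^1$.
Green's formula gives
\begin{align}
\int_\D\log|\zeta|^{-2}\,u_{\zeta\bar\zeta}\,dm&=\av u-u(0),\label{G1}\\
\int_\D u_{\zeta\bar\zeta}\,dm&=\lim_{r\uparrow1}\tfrac12\av{\partial_ru}_r
=\lim_{r\uparrow1}\frac{\av u-\av u_r}{2(1-r)}.\label{G2}
\end{align}
For a real $(1,1)$-form $q=\ii q_{i\bar j}dz^i\wedge d\bar z^j$, write
$q(v)=q_{i\bar j}v^i\bar v^j$. As in \cite{OAI}, put
\[
A_q(f)=\int_\D q(f')\,dm,\qquad
P_q(f)=\int_\D\log|\zeta|^{-2}\,q(f')\,dm,\qquad A=A_\omega .
\]
These are finite for holomorphic discs $f$ with relatively compact image and
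finite area $A(f)$.

\begin{lemma}\label{confine}
Suppose that $M$ is taut. For every compact $E_1\subset M$ and $A_0>0$, there
is a compact $E_2\subset M$ whose interior contains the image of every
$f\in\mathcal O(\D,M)\cap C(\overline\D,M)$ with $f(\partial\D)\subset E_1$
and $A(f)\le A_0$.
\end{lemma}

\begin{proof}
Otherwise, composing with automorphisms of $\D$, we find such discs $f_j$
with $f_j(0)\to\infty$. By tautness we may assume that they diverge
compactly. Fix $r<1$. For large $j$ we have $d(f_j(re^{i\theta}),E_1)\ge1$
for all $\theta$. Hence
\[
1\le\Bigl(\int_r^1|f_j'(se^{i\theta})|\,ds\Bigr)^2
\le\log\frac1r\int_r^1|f_j'(se^{i\theta})|^2s\,ds .
\]
Integration in $\theta$ gives $A_0\ge2/\log(1/r)$, which is false for $r$
near $1$.
\end{proof}

The next lemma is known \cite[Section 4]{OAI}. We recall its ingredients to
make clear that $M$ need not be compact.

\begin{lemma}\label{frame}
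Let $g$ be a Hermitian metric on $M$. Let $f:\overline\D\to M$ be continuous,
holomorphic on $\D$, and of class $W^{1,p}$ with $p>2$. After decreasing
$p>2$ if necessary, the following hold.
\begin{itemize}
\item[\rm(a)] The bundle $f^*T^{1,0}M$ has a $W^{1,p}$ frame $s_1,\dots,s_n$
on $\overline\D$ that is holomorphic on $\D$ and $g$-unitary on $\partial\D$.
\item[\rm(b)] There is a holomorphic family $f_t$ of holomorphic $W^{1,p}$
discs, for $t$ near $0\in\C^n$, with $f_0=f$, $f_t(0)=f(0)$ and
$\partial_{t_i}f_t|_{t=0}=\zeta s_i$.
\end{itemize}
\end{lemma}

\begin{proof}
In any $W^{1,p}$ frame, the operator $\bar\partial$ has coefficients in
$L^p$. Extend them by zero to $\C$. The local invertible $W^{1,p}$ solutions
define a holomorphic bundle on $\C$, which is trivial. This gives a
holomorphic $W^{1,p}$ frame on $\overline\D$. Now apply to its Gram matrix
the Wiener--Masani factorization \cite{WM}, with the regularity proved in
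\cite[Section 4]{OAI}: if $N$ is a positive definite $W^{1,p}$ matrix on
$\overline\D$, there is a holomorphic matrix $B$, invertible on $\overline\D$
and of class $W^{1,p_0}$ for some $p_0>2$, with $B^*NB=I$ on $\partial\D$.
This proves (a).

By Forstneri\v c \cite[Theorem 1.1]{Fo}, the holomorphic $W^{1,p}$ discs in
any complex manifold form a complex Banach manifold. Its tangent space at $f$
consists of the holomorphic $W^{1,p}$ sections of $f^*T^{1,0}M$. By (a),
evaluation at $0$ is a submersion at $f$. The vectors $\zeta s_i$ are tangent
to its fiber, and (b) follows.
\end{proof}

\subsection{The K\"ahler case}

\begin{theorem}\label{kahler}
Let $M$ be taut and let $h$ be a complete K\"ahler metric on $M$. Suppose
that for some $o\in M$ we have $|v|\le F_K(o;v)$ for all $v\in T_o^{1,0}M$.
\begin{itemize}
\item[\rm(a)] If $S\ge-n(n+1)$ and $\vol(B_R)\le Ce^{CR}$, then
$S\equiv-n(n+1)$.
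\item[\rm(b)] If $H\ge-4$, then $H\equiv-4$.
\end{itemize}
\end{theorem}

\begin{proof}
Part (b) follows from (a), Proposition \ref{volume} and \eqref{berger}.
Suppose that (a) fails, and take $c_0,C_1,E,\beta,w_\tau$ from Lemma
\ref{weights}. Fix $\kappa\in(0,1)$ with $y_0:=c_0+\log\kappa>0$. On the
closed unit ball of $T_o^{1,0}M$ put $\psi(v)=-\log(1-\kappa|v|^2)$. In
unitary coordinates,
\begin{equation}\label{psi}
(\psi_{a\bar b})>0,\qquad\det(\psi_{a\bar b})=\kappa^ne^{(n+1)\psi}.
\end{equation}
By hypothesis, every holomorphic disc with $f(0)=o$ satisfies $|f'(0)|\le1$.
Define a closed form and two functionals by
\begin{align*}
\rho_\tau&=\tfrac1n\Ric-\ddb w_\tau,\\
Y_\tau(f)&=y_0+\tfrac{n+1}{n}\,\psi(f'(0))+P_{\rho_\tau}(f),\\
\cJ_\tau(f)&=e^{-Y_\tau(f)}+\varepsilon\log(1+A(f)).
\end{align*}
Here $\varepsilon>0$ is fixed until the end of the proof. Put
$A_0=e^{1/\varepsilon}$ and $E_1=\{d(\cdot,E)\le1\}$, and take $E_2$ from
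Lemma \ref{confine}. Let $\cF$ be the set of holomorphic discs of finite area
with $f(0)=o$ and $f(\D)\subset E_2$. This set does not depend on $\tau$.

\textbf{Step 1.} Existence and regularity of a minimizer.
By tautness, the holomorphic discs with image in $E_2$ form a compact family.
It is invariant under automorphisms of $\D$, so its members satisfy
\begin{equation}\label{bloch}
|f'(\zeta)|\le C/(1-|\zeta|).
\end{equation}
The constant disc has $\cJ_\tau=e^{-y_0}<1$. So a minimizing sequence in
$\cF$ eventually has area at most $A_0$. Along a locally uniformly convergent
subsequence, $A$ is lower semicontinuous. The term $P_{\rho_\tau}$ is
continuous along it, because the areas are bounded and $\log|\zeta|^{-2}$
tends to $0$ at $\partial\D$. Thus $\cJ_\tau$ attains its minimum
$j_\tau\in(0,1)$ on $\cF$ at some disc $f$, depending on $\tau$. Comparison
with the constant disc gives
\begin{equation}\label{basic}
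Y_\tau(f)\ge y_0,\qquad A(f)\le A_0 .
\end{equation}

Next compare $f$ with $f^r(\zeta)=f(r\zeta)$. We have
\[
P_{\rho_\tau}(f)-P_{\rho_\tau}(f^r)
=\int_\D\min(\log|\zeta|^{-2},\log r^{-2})\,\rho_\tau(f')\,dm=O(1-r).
\]
So $Y_\tau(f)-Y_\tau(f^r)=O(1-r)$, and minimality gives
\begin{equation}\label{tail}
\int_{r<|\zeta|<1}|f'|^2\,dm=O(1-r).
\end{equation}
By \eqref{bloch} and \eqref{tail}, the integral of $|f'|^{5/2}$ over
$\{2^{-k-1}<1-|\zeta|<2^{-k}\}$ is $O(2^{-k/2})$. Hence $f\in W^{1,5/2}$, and
$f$ extends continuously to $\overline\D$.

By \eqref{tail}, $\av{|f'|^2}_r$ is bounded along some sequence
$r\uparrow1$. So $f|_{\partial\D}$ is of class $W^{1,2}$. In a chart near a
boundary point, $f$ is therefore the sum of the Poisson integral of a
$W^{1,2}$ function and a harmonic function that vanishes on an arc. It
follows that, in local charts,
\begin{equation}\label{L2}
f'(re^{i\theta})\longrightarrow f'(e^{i\theta})\quad\text{in }L^2(d\theta)
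\text{ as }r\uparrow1,
\end{equation}
where $|f'(e^{i\theta})|$ is the speed of the boundary curve.

\textbf{Step 2.} Shrinking the source disc.
Put
\[
\nu=\frac{\varepsilon e^{Y_\tau(f)}}{1+A(f)},\qquad C_2=\frac2{1-\kappa}.
\]
We claim that every function $\mu\ge0$ that is harmonic on $\D$ and
continuous on $\overline\D$ satisfies
\begin{equation}\label{inward}
\nu\av{\mu|f'|^2}\le\int_\D\mu\,\rho_\tau(f')\,dm+C_2\,\mu(0).
\end{equation}
By uniform approximation we may assume that $\mu=\operatorname{Re}\Xi>0$ on
$\overline\D$, with $\Xi$ a holomorphic polynomial. For small $t>0$, the map
$\phi_t(\zeta)=\zeta e^{-t\Xi(\zeta)}$ embeds $\overline\D$ in $\D$ and fixes
$0$. Thus $f\circ\phi_t\in\cF$. The boundary of $\phi_t(\D)$ is a polar graph
$r=1-t\mu(e^{i\theta})+O(t^2)$. On $\phi_t(\D)$ we have, uniformly,
\[
\log|\phi_t^{-1}(\zeta)|^{-2}=\log|\zeta|^{-2}-2t\mu(\zeta)+O(t^2).
\]
Change variables in $A$ and $P_{\rho_\tau}$. By \eqref{L2} and dominated
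convergence, the right derivatives along $f\circ\phi_t$ at $t=0$ are
\[
\dot A=-2\av{\mu|f'|^2},\qquad
\dot P_{\rho_\tau}=-2\int_\D\mu\,\rho_\tau(f')\,dm,\qquad
\dot\psi=-\frac{2\mu(0)\kappa|f'(0)|^2}{1-\kappa|f'(0)|^2}.
\]
Minimality gives $\dot Y_\tau\le\nu\dot A$, and \eqref{inward} follows.

\textbf{Step 3.} For $\tau=2^{-k}$ with $k$ large, the set $f(\overline\D)$
lies in the interior of $E_2$.
In this step, constants may depend on $\varepsilon$ and $E_2$ but not on
$\tau$. Put $Q_\tau=\tau^{-1}\av{\beta^2\circ f}$. By \eqref{G1},
\[
Y_\tau(f)=\log\kappa+\tfrac{n+1}n\psi(f'(0))+\tfrac1nP_{\Ric}(f)
-\av{w_\tau\circ f}.
\]
Hence $Y_\tau(f)\le C$, by \eqref{bloch}, \eqref{basic} and $w_\tau\ge-1$.
The same formula for $Y_{2\tau}(f)$ and (W4) give
$Y_{2\tau}(f)\ge Y_\tau(f)+Q_\tau/2$. Therefore
\[
j_{2\tau}\le\cJ_{2\tau}(f)\le j_\tau-e^{-C}(1-e^{-Q_\tau/2}).
\]
Since $0<j_\tau<1$, summing over $\tau=2^{-k}$ shows that $Q_\tau\to0$ along
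this sequence.

Now take $\mu=1$ in \eqref{inward}. We have $|A_{\Ric}(f)|\le C$. By
\eqref{G2} and \eqref{L2},
\[
\nu\av{|f'|^2}\le C+\av{(|\partial w_\tau|\circ f)\,|f'|}.
\]
Since $\nu\ge\varepsilon/(1+A_0)$, the Cauchy--Schwarz inequality and (W3)
give $\av{|f'|^2}\le C\tau^{-1}(1+Q_\tau)$. So the part of the curve
$f|_{\partial\D}$ outside $E$ has length at most
\[
C\av{(\beta\circ f)|f'|}\le C\sqrt{Q_\tau(1+Q_\tau)}\longrightarrow0 .
\]
For large $k$ the curve meets $E$, because $\av{\beta^2\circ f}\to0$. Thus
$f(\partial\D)\subset E_1$ for large $k$, and Lemma \ref{confine} proves the
assertion.

\textbf{Step 4.} An upper bound for the second variation.
Fix $\tau$ as in Step 3, and write $Y=Y_\tau$, $\rho=\rho_\tau$ and
$\ell=\lambda_\tau\circ f$. Apply Lemma \ref{frame} with $g=e^{w_\tau}h$. By
Step 3, $f_t\in\cF$ for small $t$. Put
$\cL=\sum_i\partial_{t_i}\partial_{\bar t_i}|_{t=0}$.

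For a smooth form $q$, the map $t\mapsto q(f_t')$ is smooth with values in
$L^{p/2}(\D)$. So we may differentiate $A_q$ and $P_q$ under the integral. If
$q$ is closed, local potentials give, at $t=0$,
\begin{equation}\label{closed}
\partial_{t_i}\partial_{\bar t_i}\,q(f_t')
=\partial_\zeta\partial_{\bar\zeta}\,q(\zeta s_i),\qquad
\partial_{t_i}|f_t'|^2=\partial_\zeta\,h(\zeta s_i,\overline{f'}).
\end{equation}
By Stokes' theorem and \eqref{L2},
$\partial_{t_i}A=\av{h(s_i,\overline{f'})}$. On $\partial\D$ the frame
$\ell^{-1/2}s_i$ is $h$-unitary. Hence
\begin{equation}\label{dA}
\sum_i|\partial_{t_i}A|^2\le\av{\ell|f'|^2}.
\end{equation}

Let $u=\frac1n\log\det\bigl(g(s_i,\bar s_j)\bigr)$. Then $u=0$ on
$\partial\D$, and $u_{\zeta\bar\zeta}=-\rho(f')\in L^{p/2}$. Thus
\begin{equation}\label{u0}
u(0)=P_\rho(f).
\end{equation}
Also $u\in W^{2,p/2}(\D)$, so $u(re^{i\theta})/(1-r)$ converges in
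$L^1(d\theta)$ to the trace of $-\partial_ru$. Let $\mu$ be the harmonic
extension of $\ell|_{\partial\D}$. Green's formula gives
\begin{equation}\label{flux}
\lim_{r\uparrow1}\frac{\av{\ell u}_r}{2(1-r)}=-\tfrac12\av{\mu\,\partial_ru}
=\int_\D\mu\,\rho(f')\,dm .
\end{equation}
By the arithmetic--geometric mean inequality,
\[
\sum_i|\zeta s_i|^2\ge n|\zeta|^2\ell e^u\ge n|\zeta|^2\ell(1+u),
\]
with equality on $\partial\D$. Combining this with \eqref{closed},
\eqref{G2} and \eqref{flux}, we obtain
\[
\cL A\le n\Bigl(\av\ell+A_{\ddb\lambda_\tau}(f)
-\int_\D\mu\,\rho(f')\,dm\Bigr).
\]
Now use (W2), \eqref{inward} and $\mu(0)=\av\ell\le e$. This gives
\begin{equation}\label{LA}
\cL A\le C_3(1+A(f))-n\nu\av{\ell|f'|^2},\qquad
C_3=n\bigl(C_1+e(1+C_2)\bigr).
\end{equation}
Note that $C_3$ depends neither on $\varepsilon$ nor on $\tau$.

The function $\cJ_\tau(f_t)$ has a minimum at $t=0$. The first order
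condition is $\partial_{t_i}Y=\nu\,\partial_{t_i}A$. The condition
$\cL\cJ_\tau\ge0$ implies $\cL Y\le\sum_i|\partial_{t_i}Y|^2+\nu\cL A$. By
\eqref{dA} and \eqref{LA},
\begin{equation}\label{upper}
\cL Y\le(1-n)\nu^2\av{\ell|f'|^2}+C_3\nu(1+A(f))
\le C_3\,\varepsilon e^{Y(f)}.
\end{equation}

\textbf{Step 5.} A lower bound for the second variation.
By \eqref{closed}, \eqref{G1} and (W1),
\[
\cL P_\rho=\sum_i\av{\rho(s_i)}
=\av{\ell\cdot(S/n-\Box w_\tau)\circ f}\ge-(n+1)-C_1\tau .
\]
The map $t\mapsto f_t'(0)\in T_o^{1,0}M$ is holomorphic, and its partial
derivatives at $0$ are the vectors $s_i(0)$. By \eqref{u0} and
$\ell(0)=e^{c_0}$, their Gram determinant for $h$ is $e^{n(c_0+P_\rho(f))}$.
The arithmetic--geometric mean inequality and \eqref{psi} give
\[
\cL\,\psi(f_t'(0))=\sum_i\psi_{a\bar b}\,s_i^a(0)\overline{s_i^b(0)}
\ge n\kappa\,e^{\frac{n+1}n\psi(f'(0))}e^{c_0+P_\rho(f)}=ne^{Y(f)}.
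\]
Hence
\begin{equation}\label{lower}
\cL Y\ge(n+1)\bigl(e^{Y(f)}-1\bigr)-C_1\tau .
\end{equation}

Combine \eqref{upper} and \eqref{lower}, divide by $e^{Y(f)}$, and use
$Y(f)\ge y_0>0$. We find
\[
(n+1)(1-e^{-y_0})\le C_3\varepsilon+C_1\tau .
\]
Letting first $\tau=2^{-k}\to0$ and then $\varepsilon\to0$ gives a
contradiction.
\end{proof}

\subsection{The K\"ahler--Finsler case}\label{sub-KF}

\begin{proof}[Proof of Theorem \ref{onepoint}]
The hypotheses lift to the universal cover, so assume that $M$ is simply
connected. Let $h_0$ be given by Theorem \ref{berwald}. Since $F$ is
invariant under parallel transport, it is uniformly equivalent to the norm of
$h_0$. Thus $h_0$ is complete. By the de Rham theorem, $(M,h_0)$ is a product
of complete, simply connected, irreducible K\"ahler manifolds. There is no
flat factor, because $M$ is taut.

View each factor $N$ as a totally geodesic submanifold through $o$. It is
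taut, $F|_N$ has holomorphic curvature at least $-4$, and at $o$ the metric
$F|_N$ is at most the Kobayashi metric of $N$. By the Berger--Simons theorem
\cite{Si}, either the holonomy group of $N$ is transitive on the unit sphere,
or $N$ is a symmetric space of rank at least two.

In the first case, $F|_N$ is a constant multiple of the norm of $h_0|_N$. By
Theorem \ref{kahler}(b) it has constant holomorphic curvature $-4$. By the
classification of complex space forms, $(N,F|_N)$ is $\B^n$ of the
appropriate dimension with its Kobayashi metric. In the second case $N$ is of
noncompact type, since a taut manifold contains no rational curve. So
$(M,h_0)$ is a Hermitian symmetric space of noncompact type.

Suppose that its rank is at least two. The polydisc theorem
\cite[Chapter 5]{Mok} gives a totally geodesic holomorphic embedding
$\iota:\D^2\to M$ with $\iota(0)=o$, for which $\iota^*h_0$ is a product of
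multiples of the Poincar\'e metric. On $\D\times\{0\}$ the metric $\iota^*F$
is parallel, so it equals $c|d\zeta|/(1-|\zeta|^2)$ for some $c>0$. Its
curvature is $-4/c^2\ge-4$, so $c\ge1$. On the other hand, the discs
$\zeta\mapsto\iota(\zeta,t\zeta)$ show that
\[
F\bigl(o;d\iota_0(1,t)\bigr)\le F_K\bigl(o;d\iota_0(1,t)\bigr)\le1,
\qquad|t|<1 .
\]
Thus $t\mapsto G(o;d\iota_0(1,t))$ has a maximum at $t=0$. This is
impossible, since the function is strictly subharmonic by strong
pseudoconvexity.

So $M$ has rank one. It then has a single factor, which belongs to the first
case. Hence $M$ is biholomorphic to $\B^n$, and $F=F_K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $M$ is covered by $\B^n$, then $F_K$ is the quotient of the complete
K\"ahler metric of $\B^n$ with holomorphic curvature $-4$. Conversely, let
$F_K$ be a complete K\"ahler--Finsler metric. Then $M$ is complete
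hyperbolic, hence taut. By Lemma \ref{wong}, $H_{F_K}\ge-4$. So Theorem
\ref{onepoint} applies to $F=F_K$.
\end{proof}

We close with a limitation of the method. The K\"ahler condition is used in
\eqref{berger}, in Proposition \ref{volume} and in \eqref{closed}. The proof
does not decide whether a complete Kobayashi metric that is only assumed to
be Hermitian must come from the ball.

\end{document}
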